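# Rigorous bounds on the absorbing-state transition of the fixed-energy Bak–Tang–Wiesenfeld sandpile

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Bak–Tang–Wiesenfeld sandpile on the square lattice as a closed system, with grains initially placed at random. Simulations put its absorbing-state transition very close to the stationary density $17/8$ of the driven model. The known rigorous bounds are only $2\le\zeta_c<3$. We prove that
$$2.08\le\zeta_c\le2.18 .$$
On a torus the same bounds hold up to a probability exponentially small in the volume. The proof uses the nonergodicity of the model. We show that almost all sectors defined by the toppling invariants become active near density $17/8$, and that a random initial state is spread over too many sectors to select the exceptional ones.

## I. INTRODUCTION

A fixed-energy sandpile (FES) follows the toppling rules of a driven sandpile [1], without addition or loss of grains. Its conserved density $\zeta$ controls a transition between an absorbing and an active phase. Vespignani, Dickman, Muñoz and Zapperi [2] simulated three such models and singled out the Bak–Tang–Wiesenfeld (BTW) model for its lack of ergodicity. They measured $\zeta_c=2.1250(5)$ and identified this with the stationary density of the driven pile, now known to be exactly $17/8$ [3,4].

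Larger simulations by Fey, Levine and Wilson [5] gave $\zeta_c=2.125288$, so the two densities appear to be very close but unequal. Levine [6] proved that on a fixed finite graph they agree in the limit of initial heights tending to $-\infty$. That theorem does not cover the initial condition of Refs. [2,5], in which grains are dropped on an empty lattice.

For this initial condition little has been proved. Densities below 2 are absorbing and densities above 3 are active, on tori [7] and on $\mathbb Z^2$ [8]. Hough, Jerison and Levine [9] lowered the upper bound on $\mathbb Z^2$ to $3-\epsilon$, with an unspecified $\epsilon>0$. We know of no better bounds. Any improvement must use more than the mean height: for every mean in $(2,3]$, some independent initial heights stabilize and others do not [9,10].

In this paper we narrow the interval from a width of nearly 1 to $0.1$.

**Theorem.**

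(i) *Place $N$ grains independently and uniformly on the $L\times L$ torus, with $L$ sufficiently large. If $N\le2.08L^2$, activity persists forever with probability at most $\exp(-10^{-5}L^2)$. If $N\ge2.18L^2$, activity stops with probability at most $\exp(-10^{-5}L^2)$.*

(ii) *On $\mathbb Z^2$, take independent Poisson heights of mean $\zeta$. If $\zeta\le2.08$, then almost surely every site topples finitely often. If $\zeta\ge2.18$, then almost surely every site topples infinitely often, and under parallel updating the density of active sites satisfies $\inf_t\rho_a(t)>0$.*

No simulation is used. Every decimal number in the proof comes from a displayed elementary expression.

The paper is organized as follows. Section II reduces activity to an inequality between conserved quantities. Section III bounds the number of exceptional sectors, and Sec. IV bounds the concentration of the initial state on sectors. Section V proves the theorem and quantifies the nonergodicity. Open questions and a summary follow in Secs. VI and VII. The Appendix contains two calculations needed in Sec. IV.

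## II. THE MODEL AND ITS SECTORS

Let $V=(\mathbb Z/L\mathbb Z)^2$ and $n=L^2$, and write
$$(\Delta u)_x=4u_x-\sum_{y\sim x}u_y .$$
A site with height $z_x\ge4$ is active, and toppling it replaces $z$ by $z-\Delta\delta_x$.

A *sector* is a class of integer configurations modulo $\Delta\mathbb Z^V$. The dynamics never leaves a sector. We call a sector *absorbing* if it contains an integer configuration with all heights at most 3, and *active* otherwise.

The least action principle [10] states that if $u\ge0$ is integer valued and $z-\Delta u\le3$, then no legal sequence started from $z$ topples $x$ more than $u_x$ times. Since a constant may be added to $u$, this has three consequences, for any order of updating:

- The dynamics stops if and only if the sector is absorbing.
- Adding grains preserves activity.
- If every site can be made to topple, the sector is active. (Otherwise normalize $\min u=0$.)

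Fix a site $o$. The sectors with a given total mass $N$ are labeled by the sandpile group
$$\mathcal G=\mathbb Z^V/(\Delta\mathbb Z^V+\mathbb Z\delta_o).$$
Its order $\kappa$ is the number of spanning trees. Each element is represented by exactly one recurrent configuration $r$ of the pile with sink $o$ [11]. Its *level* is
$$\ell=\sum_{x\ne o}r_x-2n+4 .$$

At total mass $N$, this representative has height $N-2n+4-\ell$ at $o$. If that height is at most 3, the sector is absorbing. Otherwise $o$ can topple, and by the burning test [11] every other site then topples. We obtain a known criterion, which also underlies Ref. [6]:
$$\text{a sector is active}\iff \ell\le N-2n. \tag{1}$$

By Merino's theorem [12], the level is counted by the Tutte polynomial at $x=1$:
$$\sum_{\mathcal G}y^\ell=T(y):=\sum_A(y-1)^{k(A)} . \tag{2}$$
Here $A$ runs over connected spanning subgraphs, and $k(A)=|A|-n+1$.

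Let $\pi$ be the uniform measure on $\mathcal G$. The mean level $\Lambda=T'(1)/\kappa$ is the ratio of the number of connected spanning subgraphs with one cycle to the number of spanning trees. It satisfies
$$\Lambda=n/8+o(n). \tag{3}$$
For planar boxes this is the result of Refs. [3,4]. To transfer it to the torus, write $\Lambda$ as the mean of $\sum_e1/|C_e|$, where $e$ runs over the edges outside a uniform spanning tree and $C_e$ is the cycle that $e$ closes. Terms with $|C_e|\le R$ are local, and each remaining term is below $1/R$. Tori and boxes have the same local spanning-tree limit [13], so Eq. (3) follows.

## III. COUNTING THE EXCEPTIONAL SECTORS

We need explicit bounds, exponential in the volume, on both tails of the level.

**Proposition 1.** *For $0<a<1/2$ and $q=1-a^2/(1-a)$,*
$$T\!\left(\frac{1-2a}{q}\right)\le\kappa\,q^{-(n+1)}e^{-2a\Lambda}. \tag{4}$$
*For $t\ge0$,*
$$T(1+t)\le\kappa\,e^{\Lambda t+(n+1)t^2/3}. \tag{5}$$

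### A. Low levels

To prove Eq. (4) we compare $T$ with the volume of a convex body. The use of zonotope volumes to obtain inequalities for spanning trees goes back to Stanley [14]. Here we move the facets of the zonotope inward.

Let $G$ be a connected multigraph with a root $o$, in which every other vertex has degree at most 4 and carries no loop. For an antisymmetric function $x$ on directed edges, give the directed edge $e$ the length $\frac12+x_e$. Lengths of closed walks depend only on $x$ modulo gradients.

The quotient space $X(G)$ has dimension $g=|E(G)|-|V(G)|+1$. Choosing the representative that vanishes on a spanning tree gives coordinates on it. Volume does not depend on the tree, because the coordinate changes are invertible integer matrices.

Let $K_a(G)\subset X(G)$ be the set on which every directed simple cycle has length at least $a$. Loops and pairs of parallel edges count as cycles. Let $V_a(G)$ be its volume, equal to 1 if $g=0$. Adding the gradient of the shortest-path distance from $o$, with the appropriate sign, shows that $K_0(G)$ is the image of the cube $|x_e|\le\frac12$.

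*Deletion and contraction.* Take an edge $e$ at the root. If it is a loop, $V_a(G)=(1-2a)V_a(G-e)$. If it is a bridge, $V_a(G)=V_a(G/e)$.

Otherwise let $e=ou$. For $y\in X(G-e)$ put $\rho(y)=d(o,u)+d(u,o)$, where $d$ is the least length of a simple directed path in $G-e$. The cycles through $e$ confine $x_e$ to an interval of length $1+\rho-2a$. Hence
$$V_a(G)=\int_{K_a(G-e)}(1+\rho-2a)\,dy .$$

Contracting $e$ preserves the space $X(G)$ and removes the constant $\frac12$ from both lengths of $e$. The interval then has length $(\rho-2a)_+$. Cycles of $G-e$ through both $o$ and $u$ cease to be simple, but their constraints hold automatically when $\rho\ge2a$. Thus
$$V_a(G/e)=\int_{K_a(G-e)}(\rho-2a)_+\,dy ,$$
and
$$V_a(G)=V_a(G/e)+V_a(G-e)-\int_{K_a(G-e)}(2a-\rho)_+\,dy. \tag{6}$$
At $a=0$ this shows that $V_0(G)$ is the number of spanning trees of $G$.

*The error term.* The closed walk defining $\rho$ splits into simple cycles, each of length at least $a$, and edges crossed in both directions, each contributing 1. If $\rho<2a$, it is therefore a single simple cycle through $u$. So $(2a-\rho)_+\le(2a-m)_+$, where $m(y)$ is the least length of a simple cycle through $u$ in $G-e$.

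Slice $K_a(G-e)$ by varying only the edges at $u$. There are at most three such edges, related by one gradient, so the slices have dimension at most 2. Represent a point of a slice in the cube, and set its entries at $u$ to zero. This gives a point $y^*$ of the same slice with $m(y^*)\ge1$.

For $a\le r\le2a$, shrink the slice toward $y^*$ by the factor $\theta=(1-r)/(1-a)$. The image lies in $\{m\ge r\}$. The fraction of the slice with $m<r$ is therefore at most
$$1-\theta^2\le\frac{2(r-a)}{1-a}.$$
Integrating over $r$ bounds the error term in Eq. (6) by $a^2V_a(G-e)/(1-a)$. Thus
$$V_a(G)\ge V_a(G/e)+qV_a(G-e).$$

Deleting or contracting an edge at the root preserves our assumptions on $G$. Induction with the Tutte recursion now gives
$$V_a(G)\ge q^g\,T_G\!\left(\frac{1-2a}{q}\right). \tag{7}$$

*Convexity.* The set $\{(a,x):x\in K_a\}$ is convex, so $\log V_a$ is concave by the Brunn–Minkowski inequality [15].

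Each directed simple cycle $C$ defines a facet of $K_0(G)$. In coordinates from a tree containing all but one edge of $C$, this facet is a translate of $K_0(G/C)$ and moves inward at unit speed with $a$. Its volume counts the connected spanning subgraphs whose only cycle is $C$.

Summing over cycles and their two directions gives $dV_a/da=-2\kappa\Lambda$ at $a=0$ for the torus. Hence $V_a\le\kappa e^{-2a\Lambda}$. With Eq. (7) and $g=n+1$, this proves Eq. (4).

### B. High levels

Fix $t>0$, and let $\langle\cdot\rangle$ denote the average over connected spanning subgraphs with weight $t^{k(A)}$. Call an edge of $A$ *removable* if it is not a bridge. Two distinct removable edges are *equivalent* if deleting both disconnects $A$, that is, if they lie on the same cycles. Let $p(A)$ be the number of equivalence classes.

We first show that
$$\operatorname{Var}k\le\langle p\rangle. \tag{8}$$
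The argument is the discrete Bochner method [16]. A related inequality involving the maximal number of classes is due to Chan and Pak [17].

Consider the reversible chain that deletes each removable edge at rate $1/t$ and inserts each absent edge at rate 1. For a function $f$, put $u_e(A)=f(A-e)-f(A)$. The generator is $\mathcal Lf=B-D$, where
$$B=\sum_PB_P,\qquad B_P=t^{-1}\sum_{e\in P}u_e(A),\qquad D=\sum_{e\notin A}u_e(A+e),$$
and $P$ runs over the classes.

Let $\sum'$ run over ordered pairs $(e,e')$ of inequivalent removable edges. The quantity $H=u_e(A-e')-u_e(A)$ is symmetric in the pair. Changing variables from $A$ to the graph with the inserted edges gives
$$\begin{aligned}
\langle D^2\rangle&=t^{-1}\Big\langle\sum u_e^2\Big\rangle+t^{-2}\Big\langle{\sum}'(u_e+H)(u_{e'}+H)\Big\rangle,\\
\langle BD\rangle&=t^{-2}\Big\langle{\sum}'u_e(u_{e'}+H)\Big\rangle,\\
\langle B^2\rangle&=t^{-2}\Big\langle{\sum}'u_eu_{e'}\Big\rangle+\Big\langle\sum_PB_P^2\Big\rangle .
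\end{aligned}$$
In $\langle(B-D)^2\rangle$ the primed terms combine to $t^{-2}\langle\sum'H^2\rangle$. Hence $\langle(\mathcal Lf)^2\rangle\ge\langle\sum_PB_P^2\rangle$.

The chain is irreducible, so we may solve $\mathcal Lf=k-\langle k\rangle$. Reversibility and the Cauchy–Schwarz inequality give
$$\operatorname{Var}k=\langle k\,\mathcal Lf\rangle=\langle B\rangle\le\big(\langle p\rangle\operatorname{Var}k\big)^{1/2},$$
which is Eq. (8).

Next let $b(A)$ count the vertices with at least three removable edges. Delete all bridges of $A$. A component that is a cycle contributes 1 to both $p$ and $k$. Any other nontrivial component, with $k_i$ independent cycles and $b_i$ such vertices, consists of $k_i+b_i-1$ paths between these vertices. Edges on one path are equivalent. Therefore $p\le k+b$.

At each vertex counted by $b$, at least three pairs of removable edges are inequivalent. If there are three removable edges, a cycle through any one of them uses exactly one of the other two, so no two are equivalent. If there are four, no three are equivalent, since a simple cycle uses only two.

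Deleting such a pair keeps $A$ connected and divides its weight by $t^2$. Let $m_x\le3$ be the number of absent edges at $x$. Then
$$3\langle b\rangle\le t^2\Big\langle\sum_x\binom{m_x}{2}\Big\rangle\le t^2\Big\langle\sum_xm_x\Big\rangle\le2t^2(n+1).$$
It follows that
$$t^2\frac{d^2}{dt^2}\log T(1+t)=\operatorname{Var}k-\langle k\rangle\le\langle b\rangle\le\tfrac23t^2(n+1).$$
Integrating twice proves Eq. (5). ∎

### C. Tail bounds

Markov's inequality and Eqs. (2)–(5) give, for any $a$ and $t$ as above,
$$\begin{aligned}
-n^{-1}\log\pi(\ell\le\lambda n)&\ge a/4+\lambda\log(1-2a)+(1-\lambda)\log q-o(1),\\
-n^{-1}\log\pi(\ell\ge\lambda n)&\ge\lambda\log(1+t)-t/8-t^2/3-o(1).
\end{aligned}$$
Taking $a$ or $t$ small, we see that active sectors are exponentially rare at every density below $17/8$, and absorbing sectors at every density above it.

For $\lambda=0.08$ and $a=0.04$ the first rate is $0.001794\ldots$. For $\lambda=0.18$ and $t=0.066$ the second is $0.001802\ldots$. By continuity there is an $\eta>0$ such that, for large $L$,
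$$\pi\big(\ell\le(0.08+\eta)n\big)\le e^{-0.00179n},\qquad \pi\big(\ell\ge(0.18-\eta)n\big)\le e^{-0.00179n}. \tag{9}$$

## IV. HOW THE INITIAL STATE SAMPLES THE SECTORS

Let $\mu$ be the distribution on $\mathcal G$ produced by independent Poisson heights of mean $\zeta$.

**Proposition 2.** *For $\zeta\ge2.08$ and large $L$,*
$$\Xi:=\kappa\sum_{s\in\mathcal G}\mu(s)^2\le e^{0.00176n}. \tag{10}$$

### A. Reduction to Gaussian sums

The characters of $\mathcal G$ are given by functions that are harmonic modulo 1 [9,11,18]. Let
$$\mathcal M_0=\{h\in\mathbb R^V:\ h_o=0,\ \nu:=\Delta h\in\mathbb Z^V\}.$$
We call $\nu_x$ the *charge* at $x$. Parseval's identity gives
$$\Xi=\sum_{h\in\mathcal M_0\cap(-\frac12,\frac12]^V}\ \prod_xe^{-2\zeta(1-\cos2\pi h_x)} .$$
Put
$$\gamma(t)=e^{-66t^2},\qquad \Phi(t)=\gamma(t)+w\gamma(t-\tfrac13)+w\gamma(t+\tfrac13),\qquad w=0.002.$$
The Appendix shows that $e^{-4.16(1-\cos2\pi t)}\le\Phi(t)$ for $|t|\le\frac12$. Hence
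$$\Xi\le\sum_{h\in\mathcal M_0}\prod_x\Phi(h_x).$$

We reduce this sum by two kinds of steps. A *weight step* replaces $\Phi$ by $\gamma$ at one site. A *charge step* imposes $\nu_x=0$ at one site. After all $2n$ steps only $h=0$ remains, and the sum equals 1. It suffices to bound the factor lost in each step.

Every intermediate sum has the form $Z=\sum_{h\in\mathcal M}\prod_x\phi_x(h_x)$, where $\mathcal M$ is a subgroup of $\mathcal M_0$ and $\phi_x\in\{\gamma,\Phi\}$. Fix a window $W\subset V$. For a shift $v$ supported in $W$ and a set $E\subset\mathcal M$, let $Z_v(E)$ be the sum over $E$ with the weights in $W$ replaced by $\gamma(h_x-v_x)$. Write $Z_0=Z_0(\mathcal M)$, so that $Z_0\le Z$.

The following estimate is of the type introduced by Banaszczyk [19].

**Lemma.** *Let $\alpha$ be a function with $\Delta\alpha\neq0$, such that $\phi_x=\gamma$ on the support of $\Delta\alpha$ outside $W$. If $\alpha\cdot(\nu-\Delta v)\ge m\ge0$ on $E$, then*
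$$Z_v(E)\le Z_0\exp\!\big(-66m^2/\|\Delta\alpha\|^2\big). \tag{11}$$

*Proof.* Put $u=m\,\Delta\alpha/\|\Delta\alpha\|^2$. On $E$,
$$\|h-v\|^2\ge\|h-v-u\|^2+m^2/\|\Delta\alpha\|^2 .$$
All weights on the support of $u$ are Gaussian. So $Z_v(E)$ is at most the stated exponential times the sum $Z_0$ with its summand translated by $v+u$. Both $\gamma$ and $\Phi$ have positive Fourier transforms. By Poisson summation, translation cannot increase that sum. ∎

### B. The order of the steps

Label the site $(x_1,x_2)$ by $[j,p]$, with row $j=x_1+x_2$ and position $p=(x_1-x_2)/2$. Its neighbors are $[j\pm1,p\pm\frac12]$. We treat the rows in increasing order. Within a row we perform all weight steps, and then all charge steps from left to right.

In each step we place the origin so that the rows $j<0$ already carry no charge, and the rows $j\le0$ have Gaussian weights. Windows lie in the rows $j\ge1$. We may then extend $\alpha$ freely to the rows $j<0$ without changing $\alpha\cdot(\nu-\Delta v)$.

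Suppose $\alpha$ is given on rows $0,1,2$ and vanishes above them. The Appendix shows that the infimum of $\|\Delta\alpha\|^2$ over finitely supported extensions is
$$Q(\alpha)=\sum_{i,j,p,p'}M_{ij}(|p-p'|)\,\alpha[i,p]\,\alpha[j,p'],\qquad M_{ij}=M_{ji}. \tag{12}$$
The entries we need are:

| Kernel | Distances | Values |
|---|---|---|
| $M_{00}$ | $0,1,2,3$ | $6+\frac{16}{\pi},\ -1-\frac{16}{3\pi},\ -\frac{16}{15\pi},\ -\frac{16}{35\pi}$ |
| $M_{01}$ | $\frac12,\frac32,\frac52$ | $-4-\frac{16}{3\pi},\ \frac{16}{5\pi},\ \frac{16}{21\pi}$ |
| $M_{11}$ | $0,1,2$ | $14+\frac{16}{\pi},\ 3-\frac{16}{3\pi},\ -\frac{16}{15\pi}$ |
| $M_{02}$ | $0,1$ | $2,\ 1$ |
| $M_{12}$ | $\frac12$ | $-8$ |
| $M_{22}$ | $0$ | $20$ |

We use finitely many test functions $\alpha$, and round each $Q$ strictly upward. The rounded values are therefore achieved by extensions of fixed finite range. These fit on the torus in all but $O(L)$ steps, at the seams of the sweep.

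An exceptional weight step loses a factor of at most $1+2w$, by the Lemma with $m=0$. For an exceptional charge step at $x$, take $\alpha=\delta_x$ and let $W$ consist of $x$ and its neighbors. Expanding the weights in $W$ shows that $\nu_x\ge1$ carries a fraction at most $e^{-66/20}+(1+2w)^5-1<0.06$ of $Z$. The same holds for $\nu_x\le-1$. So the exceptional steps together lose a factor $e^{O(L)}$.

### C. A charge step

Let the site be $[0,0]$, so that $\nu[0,-1]=0$ already. The window consists of the nine sites $[1,\pm\frac12]$, $[1,\pm\frac32]$, $[2,0]$, $[2,\pm1]$ and $[3,\pm\frac12]$. Expanding $\Phi$ there writes $Z$ as a sum of terms $Z_v$, with $v_x\in\{0,\pm\frac13\}$ and a factor $w$ for each nonzero entry.

Consider the event $\nu[0,0]\ge1$. For $v=0$, it is covered by the five cases below. The test function is listed as
$$\big(\alpha[0,-1],\alpha[0,0],\alpha[0,1];\ \alpha[1,-\tfrac12],\alpha[1,\tfrac12];\ \alpha[2,0]\big).$$
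A condition containing $\pm$ is imposed for both signs.

| Case | $\alpha$ | $m$ | $Q<$ | $e^{-66m^2/Q}<$ |
|---|---|---|---|---|
| $\nu[0,1]\le-1$ | $(1,4,-4;0,0;0)$ | 8 | 433.53 | $5.9\times10^{-5}$ |
| $\nu[0,1]\ge0,\ \nu[1,\frac12]\ge0$ | $(2,9,4;0,4;0)$ | 9 | 552.84 | $6.4\times10^{-5}$ |
| $\nu[0,1]\ge0,\ \nu[1,-\frac12]\ge0$ | $(4,9,2;4,0;0)$ | 9 | 552.84 | $6.4\times10^{-5}$ |
| $\nu[1,\pm\frac12]\le-1,\ \nu[2,0]\le0$ | $(0,4,0;-6,-6;-5)$ | 16 | 1652.93 | $3.7\times10^{-5}$ |
| $\nu[0,1]\ge0,\ \nu[1,\pm\frac12]\le-1,\ \nu[2,0]\ge1$ | $(1,5,1;-1,-1;2)$ | 9 | 610.34 | $15.8\times10^{-5}$ |

The last column sums to $3.82\times10^{-4}$.

For $v\ne0$ take $\alpha=\delta_{[0,0]}$, with $Q<11.093$ and $m=1+v[1,-\frac12]+v[1,\frac12]$. Put $\beta=66/11.093$. Relative to $Z_0$, these terms contribute at most
$$(1+2w)^7\Big[(1+2w^2)e^{-\beta}+2w\big(e^{-4\beta/9}+e^{-16\beta/9}\big)+w^2\big(e^{-\beta/9}+e^{-25\beta/9}\big)\Big]-e^{-\beta},$$
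which is below $3.69\times10^{-4}$.

Thus $\nu[0,0]\ge1$ carries a fraction at most $7.51\times10^{-4}$ of $Z$. The symmetry $h\to-h$ gives the same bound for negative charge. A charge step therefore loses a factor of at most
$$(1-0.001502)^{-1}<e^{0.001504}. \tag{13}$$

### D. A weight step

Now let the site be $[1,0]$, so that all of row 0 is free of charge. The window consists of the sites $[1,p]$ with $|p|\le2$, together with $[2,\pm\frac12]$ and $[2,\pm\frac32]$.

Write $Z=Z'+w(Z_++Z_-)$. Here $Z'$ is the sum after the step, and $Z_\pm$ has the weight $\gamma(h\mp\frac13)$ at $[1,0]$. We have $Z_0\le Z'$, and $Z_+=Z_-$ by symmetry.

Expand the remaining weights of $Z_+$ in the window. In the term with no further shift, $\nu-\Delta v$ equals $\frac13$ at $[0,\pm\frac12]$ and $\nu-\frac43$ at $[1,0]$. Four cases cover this term. The test function is listed on row 0 at positions $-\frac32,-\frac12,\frac12,\frac32$, and then on row 1 at positions $-1,0,1$.

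| Case | $\alpha$ | $m$ | $Q<$ | $e^{-66m^2/Q}<$ |
|---|---|---|---|---|
| $\nu[1,0]\le0$ | $(0,0,0,0;0,-1,0)$ | $4/3$ | 19.10 | 0.0022 |
| $\nu[1,1]\le-1$ | $(0,1,0,-1;0,0,-2)$ | $7/3$ | 72.38 | 0.0070 |
| $\nu[1,-1]\le-1$ | $(-1,0,1,0;-2,0,0)$ | $7/3$ | 72.38 | 0.0070 |
| $\nu[1,0]\ge1,\ \nu[1,\pm1]\ge0$ | $(1,3,3,1;1,1,1)$ | $5/3$ | 56.11 | 0.0382 |

The last column sums to $0.0544$.

For the terms with further shifts take $\alpha=\delta_{[0,-1/2]}+\delta_{[0,1/2]}$, with $Q<16.791$ and $m=\frac23+v[1,-1]+v[1,1]$. With $\beta'=66/16.791$, they contribute at most
$$(1+2w)^6\Big[(1+2w^2)e^{-4\beta'/9}+2w\big(e^{-\beta'/9}+e^{-\beta'}\big)+w^2\big(1+e^{-16\beta'/9}\big)\Big]-e^{-4\beta'/9},$$
which is below $0.0070$. Sites of the window that are already Gaussian only remove terms from this bound.

Hence $Z_+\le0.0614Z'$, and a weight step loses a factor of at most
$$1+2w(0.0614)<e^{0.000246}. \tag{14}$$
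Equations (13) and (14) give $\log\Xi\le0.00175n+O(L)$, which proves Proposition 2. ∎

## V. THE PHASE TRANSITION

By the Cauchy–Schwarz inequality and Eq. (10), every set $\mathcal A\subset\mathcal G$ satisfies
$$\mu(\mathcal A)^2\le e^{0.00176n}\,\pi(\mathcal A)\qquad(\zeta\ge2.08). \tag{15}$$
The theorem follows because the exponent in Eq. (9) is larger than the one in Eq. (15).

### A. The torus

By monotonicity it suffices to treat $N=\lfloor2.08n\rfloor$ and $N=\lceil2.18n\rceil$. Take Poisson heights of mean $2.08$ or $2.18$, respectively. Their total equals $N$ with probability at least $c/\sqrt n$, for a constant $c>0$. Conditioned on this event, the grains are independent and uniform.

By Eq. (1), activity in the first case requires $\ell\le0.08n$, and absorption in the second requires $\ell>0.18n$. Equations (9) and (15) bound either probability by
$$c^{-1}\sqrt n\,\exp(-1.5\times10^{-5}n).$$
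This proves part (i).

### B. The infinite lattice

Stabilization on $\mathbb Z^2$ does not depend on the toppling procedure and is monotone in the heights [8]. We use parallel updating. If one site topples infinitely often, then so do its neighbors, and hence all sites. By ergodicity this event has probability 0 or 1. Up to any fixed time, the history of a site has the same law on $\mathbb Z^2$ as on every sufficiently large torus.

*Absorbing phase.* Suppose that all sites topple infinitely often at $\zeta=2.08$. Given $\epsilon>0$, choose a time by which the origin has toppled with probability at least $1-\epsilon$. On a large torus, let $U$ be the set of sites that have not toppled by that time. With probability at least $1/3$, both $|U|\le2\epsilon n$ and $N\le(2.08+\epsilon)n$.

Add four grains at each site of $U$. Every site can now topple, so the new sector is active. By Eq. (1), its level is at most $(0.08+9\epsilon)n$.

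The original element of $\mathcal G$ therefore lies in one of at most $\sum_{j\le2\epsilon n}\binom nj$ translates of $\{\ell\le(0.08+9\epsilon)n\}$. For small $\epsilon$, Eq. (9) bounds the $\pi$-measure of their union by $e^{-0.00178n}$. By Eq. (15) its $\mu$-measure tends to zero, a contradiction.

*Active phase.* Let $\zeta\ge2.18$, and suppose that $\inf_t\rho_a(t)=0$. Under parallel updating $z_x(t)\le\max\{z_x(0),7\}$, so the heights are uniformly integrable. Given $\epsilon>0$, there is thus a time at which $\xi_x=(z_x(t)-3)_+$ has mean at most $\epsilon$.

On a large torus, with probability at least $1/3$, both $\sum_x\xi_x\le2\epsilon n$ and $N\ge(2.18-\epsilon)n$. The configuration $z(0)-\xi$ lies in an absorbing sector, so its level exceeds $(0.18-3\epsilon)n$.

There are at most $\binom{n+\lfloor2\epsilon n\rfloor}{n}$ choices of $\xi$. For small $\epsilon$, Eqs. (9) and (15) again give a contradiction. Hence $\inf_t\rho_a(t)>0$. This excludes stabilization and proves part (ii). ∎

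### C. Nonergodicity

Proposition 2 also quantifies the dependence on the initial state observed in Ref. [2]. Fix $\zeta\ge2.08$, and run two independent trials with $N=\lceil\zeta n\rceil$. The probability $P_{\rm same}$ that they lie in the same sector is at least $1/\kappa$. Conditioning as above bounds it by $O(n)\,\Xi/\kappa$.

The tree entropy is $\lim n^{-1}\log\kappa=4\mathsf G/\pi=1.16624\ldots$, where $\mathsf G$ is Catalan's constant [13]. For large $L$, therefore,
$$e^{-1.167L^2}\le P_{\rm same}\le e^{-1.164L^2}.$$
Trials in different sectors never visit a common configuration. The collision entropy of the conserved sector exceeds $99.8\%$ of its largest possible value.

## VI. DISCUSSION AND OPEN QUESTIONS

The proof gives a reason for the closeness of the driven and fixed-energy densities that does not require them to be equal. The driven pile weights all sectors equally, and by Proposition 1 that ensemble has its threshold exactly at $17/8$. The closed pile weights sectors according to its initial state. Proposition 2 limits the resulting bias, and hence the shift of the threshold.

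Our interval is much wider than the statistical error of the simulations. It does not decide whether $\zeta_c\ne17/8$. Nor does it prove the conjecture of Ref. [5] that the torus threshold converges to that of $\mathbb Z^2$, although it confines both to the same interval. We obtain no critical exponents, and no results for the Manna or shuffling models.

The constant in Eq. (10) is probably far from optimal. The slowest characters found in Ref. [9] suggest, heuristically, a value of order $10^{-5}$. Such a bound, combined with Proposition 1, would place $\zeta_c$ within a few thousandths of $17/8$.

## VII. SUMMARY

We proved that the two-dimensional BTW fixed-energy sandpile with randomly placed grains is absorbing for $\zeta\le2.08$ and active for $\zeta\ge2.18$. The result holds on $\mathbb Z^2$ and on large tori. It replaces the bounds $2\le\zeta_c<3$ and shows that the transition lies within $2.6\%$ of the stationary density of the driven model.

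## APPENDIX: TWO CALCULATIONS

### 1. The Gaussian majorant

By symmetry take $0\le t\le\frac12$. Put
$$\varphi(t)=66t^2-4.16(1-\cos2\pi t),\qquad Y(t)=44t-13.548 .$$
Since $\Phi\ge\gamma\,(1+e^Y)$, it suffices to show that $\varphi\le\log(1+e^Y)$.

On $[0,\frac14]$ we have $1-\cos2\pi t\ge16t^2$, so $\varphi\le0$.

On $[\frac14,\frac12]$ the function $\varphi$ is convex. For $0\le\theta\le1$,
$$\log(1+e^Y)\ge\theta Y-\theta\log\theta-(1-\theta)\log(1-\theta),$$
and the right side is linear in $t$. It is therefore enough to compare endpoint values on four intervals:

| Interval | $\theta$ | $\varphi$ at most | Linear bound at least |
|---|---|---|---|
| $[0.25,0.28]$ | 0.15 | $0,\ 0.235$ | $0.040,\ 0.238$ |
| $[0.28,0.30]$ | 0.3 | $0.235,\ 0.495$ | $0.242,\ 0.506$ |
| $[0.30,0.35]$ | 0.5 | $0.495,\ 1.480$ | $0.519,\ 1.619$ |
| $[0.35,0.50]$ | 1 | $1.480,\ 8.18$ | $1.852,\ 8.452$ |

### 2. The quadratic form

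Take the Fourier transform along rows, with wave number $k\in(-\pi,\pi)$. Put
$$c=2\cos\frac k2,\qquad s=\Big|\sin\frac k2\Big|,\qquad r=\frac{c}{2(1+s)} .$$
Then $c(r+r^{-1})=4$, and $g=\Delta\alpha$ has rows $g_j=4\alpha_j-c(\alpha_{j-1}+\alpha_{j+1})$.

Changing $\alpha$ on rows $j<0$ changes $g$ only on rows $j\le0$. The orthogonal complement of these changes consists of the square-summable functions on $j\le0$ that are harmonic for $j<0$. These have the form $f_{-j}=r^jf_0$.

The infimum of the squared norm on $j\le0$ is the squared norm of the projection onto this complement. Its spectral density is
$$(1-r^2)\,|g_0+rg_{-1}|^2=(1-r^2)\,c^2\,|r^{-1}\alpha_0-\alpha_1|^2 .$$
Adding rows 1, 2 and 3 gives
$$Q(\alpha)=\int_{-\pi}^{\pi}\frac{dk}{2\pi}\Big[(1-r^2)c^2|r^{-1}\alpha_0-\alpha_1|^2+|4\alpha_1-c\alpha_0-c\alpha_2|^2+|4\alpha_2-c\alpha_1|^2+c^2|\alpha_2|^2\Big].$$
The symbols of the kernels in Eq. (12) are therefore
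$$\hat M_{00}=6-2\cos k+8s,\qquad \hat M_{01}=-4c(1+s),\qquad \hat M_{11}=14+6\cos k+8s,$$
$$\hat M_{02}=c^2,\qquad \hat M_{12}=-8c,\qquad \hat M_{22}=16+2c^2 .$$
The function $8s$ has Fourier coefficient $16/[\pi(1-4d^2)]$ at integer distance $d$. The function $cs$ has coefficient $1/[\pi(1-d^2)]$ at half-integer distance $d$. These give the entries listed in Sec. IV B.
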